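\documentclass{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cyl}{\mathcal{C}}

\begin{document}
\title[Smooth local isometric embedding]{Infinitely degenerate Monge--Amp\`ere equations and the smooth local isometric embedding of surfaces of nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of C.-S. Lin, a smooth surface of nonnegative Gauss curvature has a $C^{r}$ local isometric embedding in $\R^{3}$ for every finite $r$, on a neighbourhood that shrinks as $r$ grows. We prove that it always has a $C^{\infty}$ local isometric embedding.

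We also show that the Monge--Amp\`ere equation $\det\nabla^{2}u=k(x)G(x,u,\p u)$, $G>0$, has a smooth convex local solution in the plane for every smooth $k\geq0$. No finite type, monotonicity or sum of squares hypothesis is imposed on $k$. In higher dimensions the same is true unless $k$ vanishes to exactly second order along a large family of line segments.

The corresponding linear assertion is false. We construct smooth functions $a\geq0$ and $f$ such that $\p_{x}^{2}u+\p_{y}(a\,\p_{y}u)=f$ has no smooth solution near the origin.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Lin \cite{Lin} in 1985, it has been an open problem whether a smooth surface of nonnegative Gauss curvature can always be realized, near a given point, as a \textbf{smooth} surface in $\R^{3}$. This is the degenerate elliptic case of the local isometric embedding problem, which goes back to Schl\"afli; see \cite{Yau} and \cite{HaHo}. It reduces to an equation of Monge--Amp\`ere type,
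\begin{equation}\label{MA}
\det\nabla^{2}u=k(x)\,G(x,u,\p u),\qquad k\geq0,\quad G>0,
\end{equation}
in which $k$ is the curvature. The difficulty is that $k$ may vanish on an arbitrary closed set, and to infinite order.

One way into this infinitely degenerate regime is to write nonnegative functions as sums of squares. The $C^{1,1}$ decomposition of Fefferman and Phong \cite{FePh} was used by Guan \cite{Gua} to bound second derivatives for degenerate Monge--Amp\`ere equations. Aiming at $C^{\infty}$ conclusions, Korobenko and Sawyer \cite{KoSa1} obtained $C^{2,\delta}$ decompositions under differential inequalities or H\"older monotonicity, and applied them to hypoellipticity in \cite{KoSa3}. They also showed that such decompositions can fail without these hypotheses. Smoothness theorems for \eqref{MA}, such as those of \cite{SaWh}, \cite{RiSaWh} and \cite{GuSa}, likewise restrict the way in which $k$ vanishes. Some restriction is needed if \emph{every} solution is to be smooth, as the case $k\equiv0$ shows. The question that makes sense for all $k$ is the following.

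\begin{problem}\label{prob1}
Does \eqref{MA} have a $C^{\infty}$ local solution for every smooth $k\geq0$?
\end{problem}

\begin{problem}\label{prob2}
Does every smooth two dimensional metric of nonnegative curvature have a $C^{\infty}$ local isometric embedding in $\R^{3}$?
\end{problem}

The answers are classical when $k(0)>0$ or the data are analytic. Lin \cite{Lin} found embeddings of class $C^{r}$ for each finite $r$, on neighbourhoods depending on $r$. Hong and Zuily \cite{HoZu} extended this to Monge--Amp\`ere equations in all dimensions. They obtained $C^{\infty}$ solutions under additional hypotheses on the zeros of $k$, notably when $k$ vanishes to finite order. To our knowledge these are the closest earlier results. In the negative direction, there is a $C^{2,1}$ metric of nonnegative curvature with no $C^{2}$ local embedding \cite{NaYu}, and there are smooth equations of Monge--Amp\`ere type, degenerate hyperbolic or mixed, with no $C^{3}$ local solution \cite{Khu}.

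We answer Problem \ref{prob2}, and Problem \ref{prob1} in the plane, in the affirmative. Zeros of infinite order turn out to be harmless in every dimension, however they are distributed. The only zeros that can interfere are the least degenerate ones.

\begin{definition}\label{quad}
Let $g$ be a smooth metric and $k\geq0$ a smooth function near $0\in\R^{n}$. The set of \emph{quadratic zeros} of $k$ is
\[
\Sigma_{k}\equiv\{x:k(x)=0,\ \p^{2}k(x)\neq0\}.
\]
We denote by $T_{k}$ the set of unit tangent vectors of open geodesic arcs contained in $\Sigma_{k}$.
\end{definition}

Here is the idea of the proof. The solutions we construct have Hessian of rank at least $n-1$. On the zero set of $k$ the linearized operator controls just one derivative, along the null direction $X$ of the Hessian. An $H^{s}$ estimate produces errors of size $s^{2}$, and absorbing them by Poincar\'e's inequality is what makes the neighbourhood shrink. We remove these errors in three steps.
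\begin{enumerate}
\item For each $s$ we use new smooth coordinates that nearly straighten $X$. By the Codazzi identity, the errors are then small at all zeros of $k$ outside $\Sigma_{k}$.
\item The errors on $\Sigma_{k}$ can be absorbed unless $\Sigma_{k}$ contains an arc of an orbit of $X$.
\item Because the equation is nonlinear, $X$ is part of the unknown. We construct a family of solutions in which $X$ rotates, and show that almost every member has no such arc.
\end{enumerate}

Elliptic regularization with tangential energy estimates goes back to Kohn and Nirenberg \cite{KoNi}, and perturbing a parabolic cylinder is Lin's starting point. Step (1) is modelled on the vector field method of Boas and Straube \cite{BoSt} for the $\bar\p$-Neumann problem. The obstruction in step (2), and the model used in our counterexample, come from the work of Barrett \cite{Bar} and Christ \cite{Chr1}, \cite{Chr2} on global irregularity for worm domains and their real analogues.

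The results are stated in Section 2. Section 3 contains the energy estimates, and Section 4 constructs the smooth solutions. The linear counterexample is in Section 5, which can be read independently. The diagram shows how the positive results depend on one another.
\[
\fbox{$\begin{array}{ccccc}
\fbox{$\begin{array}{c}\text{Lemmas \ref{energy}, \ref{chain}}\\ \text{energy estimates}\end{array}$}
&\rightarrow&
\fbox{$\begin{array}{c}\text{Theorem \ref{family}}\\ \text{rotating family}\end{array}$}
&&
\fbox{$\begin{array}{c}\text{Lemmas \ref{orbit}, \ref{codazzi}}\\ \text{orbits, Codazzi}\end{array}$}\\
&&\downarrow&\swarrow&\\
\fbox{\fbox{$\begin{array}{c}\text{Theorems \ref{embed}, \ref{plane}, \ref{general}}\\ \text{smooth solutions}\end{array}$}}
&\leftarrow&
\fbox{$\begin{array}{c}\text{Theorem \ref{provisional}}\\ \text{no arc}\Rightarrow\text{smooth}\end{array}$}
&&
\end{array}$}
\]

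\section{Statements of main theorems on embeddings and smooth solutions}

Smooth always means $C^{\infty}$. We write $\p$ for coordinate derivatives, and $\nabla^{2}u$ for the matrix $\p_{ij}u-\Gamma_{ij}^{l}\p_{l}u$ of the covariant Hessian of $u$ in a metric $g$.

\begin{theorem}\label{embed}
Let $g$ be a smooth Riemannian metric near $0\in\R^{2}$ with Gauss curvature $K\geq0$. Then some neighbourhood of $0$ has a smooth isometric embedding in $\R^{3}$.
\end{theorem}

\begin{theorem}\label{plane}
Let $k\geq0$ be smooth near $0\in\R^{2}$, and let $G$ be smooth and positive near $(0,0,0)\in\R^{2}\times\R\times\R^{2}$. Then $u_{xx}u_{yy}-u_{xy}^{2}=kG(\cdot,u,\p u)$ has a smooth convex solution near $0$. In particular, every smooth nonnegative function of two variables is locally the Gauss curvature of a smooth convex graph.
\end{theorem}

Both are cases of a theorem valid in all dimensions. Let $\mathrm{Rm}$ be the curvature tensor of $g$, and $\mathcal{H}^{n}$ the $n$-dimensional Hausdorff measure on the unit tangent bundle.

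\begin{theorem}\label{general}
Let $n\geq2$. Let $g$ be a smooth metric and $k\geq0$ a smooth function near $0\in\R^{n}$, with $|\mathrm{Rm}|\leq Ck$. Let $G$ be smooth and positive near $(0,0,0)$. Suppose that some unit vector at the origin has a neighbourhood $\mathcal{U}$ in the unit tangent bundle such that
\begin{equation}\label{null}
\mathcal{H}^{n}(T_{k}\cap\mathcal{U})=0.
\end{equation}
Then \eqref{MA} has a smooth solution near $0$ with $\nabla^{2}u\geq0$ of rank at least $n-1$. When $n=2$, condition \eqref{null} holds for every $k$.
\end{theorem}

\begin{corollary}\label{cor}
Let $g$ be Euclidean and $n\geq2$. Then \eqref{MA} has a smooth convex local solution whenever $\Sigma_{k}$ contains no line segment. This is so in particular if the Hessian of $k$ vanishes at every zero of $k$.
\end{corollary}

\begin{remark}
The last condition follows from the inequality $\sup_{|\Theta|=1}[\p_{\Theta}^{2}k]_{+}\leq Ck^{\eta}$ of \cite{KoSa1}, and it allows the zero set to be any closed set. Theorem \ref{general} also covers the case of finite order vanishing treated in \cite{HoZu}, since $T_{k}\cap\mathcal{U}$ is then empty for a suitable $\mathcal{U}$. We do not know whether \eqref{null} can be dropped when $n\geq3$. It can fail when $\Sigma_{k}$ contains pieces of infinitely many hyperplanes accumulating at the origin.
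\end{remark}

In the plane, the model for the linearization of \eqref{MA} is $\p_{x}^{2}+\p_{y}a\p_{y}$ with $a\geq0$. Here the direction $\p_{x}$ is given in advance and cannot be rotated, and the analogue of Theorem \ref{plane} fails.

\begin{theorem}\label{linear}
There are $a,f\in C^{\infty}(\R^{2})$, with $a$ a sum of two squares of smooth functions, such that
\[
\p_{x}^{2}u+\p_{y}(a\,\p_{y}u)=f
\]
has no smooth solution in any neighbourhood of the origin.
\end{theorem}

\section{Energy estimates for degenerate equations}

Write $x=(x_{1},x')$. Latin indices run over $1,\dots,n$ and Greek indices over $2,\dots,n$, and repeated indices are summed. Let $(\p')^{s}v$ be the array of all derivatives $\p_{\alpha_{1}}\cdots\p_{\alpha_{s}}v$, with its Euclidean norm and inner product. We denote the $H^{s}$ norm by $\|\cdot\|_{s}$ and the $L^{2}$ norm by $\|\cdot\|$. Balls about the origin of radius less than $2$ are regarded as subsets of the cylinder
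\[
\Cyl\equiv[-2,2]\times(\R/4\mathbb{Z})^{n-1}.
\]
All functions in Sections 3 and 4 are real.

\subsection{Linear operators}

Call
\[
Lv=A^{ij}\p_{ij}v-b^{i}\p_{i}v-cv
\]
\emph{admissible} if $A$ is symmetric and nonnegative and $A^{11}=1$. With $b'=(b^{2},\dots,b^{n})$, put
\begin{equation}\label{Xe}
X\equiv A^{1j}\p_{j},\qquad e\equiv|\p^{2}A|+|\p b'|+|c|.
\end{equation}
By the Cauchy--Schwarz inequality, $|Xf|^{2}\leq A^{ij}\p_{i}f\,\p_{j}f$. For $s\geq2$, let $L_{s}v$ be the sum of those terms in the Leibniz expansion of $(\p')^{s}Lv$ in which $v$ is differentiated at least $s$ times.

The important feature of the next lemma is that the first term on the right has a coefficient independent of $s$.

\begin{lemma}\label{energy}
Let $L$ be admissible with smooth coefficients, let $v$ be smooth, and set $V=(\p')^{s-1}v$ and $W=(\p')^{s}v$. Suppose either that $\varphi\in C_{c}^{\infty}$, or that the domain is $\Cyl$, $\varphi=1$ and $v=0$ on $\p\Cyl$. Then
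\begin{align*}
\int\varphi^{2}|XW|^{2}\leq{}&\int\varphi^{2}\Big(\tfrac12|\p_{1}b^{1}||W|^{2}+C_{s}e|\p V|^{2}+C_{s}|\p b^{1}||\p_{1}V||W|+|L_{s}v||W|\Big)\\
&+C'\int_{\operatorname{supp}\p\varphi}|\p V|^{2}.
\end{align*}
Here $C_{s}$ depends only on $s$ and $n$, while $C'$ depends also on $\|\varphi\|_{C^{2}}$, $\|A\|_{C^{1}}$ and $\|b\|_{C^{0}}$.
\end{lemma}

\begin{proof}
By Leibniz' rule,
\[
W\cdot L_{s}v=W\cdot LW+s(\p_{\alpha}A^{ij})\,\p_{ij}V\cdot\p_{\alpha}V+Q,
\]
where $Q$ collects the terms with two derivatives on $A$ or one on $b$. Since $A^{11}$ is constant, every derivative of $v$ occurring in $Q$ is a component of $\p V$. As $|W|\leq|\p V|$,
\[
|Q|\leq C_{s}\big(e|\p V|^{2}+|\p b^{1}||\p_{1}V||W|\big).
\]
Integration by parts gives
\[
-\int\varphi^{2}W\cdot LW=\int\varphi^{2}A^{ij}\p_{i}W\cdot\p_{j}W-\int\Big(\tfrac12\p_{ij}(\varphi^{2}A^{ij})+\tfrac12\p_{i}(\varphi^{2}b^{i})-\varphi^{2}c\Big)|W|^{2}.
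\]
For fixed $\alpha$ and $B^{ij}=\varphi^{2}\p_{\alpha}A^{ij}$, it also gives
\[
\int B^{ij}\p_{ij}V\cdot\p_{\alpha}V=-\int(\p_{i}B^{ij})\,\p_{j}V\cdot\p_{\alpha}V+\tfrac12\int(\p_{\alpha}B^{ij})\,\p_{i}V\cdot\p_{j}V.
\]
There are no boundary terms on $\Cyl$, because $W$, and hence each $\p_{\alpha}V$, vanishes on $\p\Cyl$. Combining these formulas proves the lemma.
\end{proof}

If $|\operatorname{div}X|\leq\frac1{10}$ on $\Cyl$ and $f=0$ on $\p\Cyl$, then expanding $\int\operatorname{div}(x_{1}f^{2}X)=0$ yields the Poincar\'e inequality
\begin{equation}\label{poincare}
\|f\|\leq5\|Xf\|.
\end{equation}

\begin{corollary}\label{coarse}
For each $s\geq2$ there is $\eta_{s}>0$ with the following property. Let $L$ be admissible with smooth coefficients on $\Cyl$, and let $v\in C^{\infty}(\Cyl)$ vanish on $\p\Cyl$.
\begin{enumerate}
\item If the coefficients of $L-\p_{1}^{2}$ have $C^{2}$ norm at most $\eta_{s}$, then $\|v\|_{s}\leq C_{s}(\|L_{s}v\|+\|\p_{1}^{2}v\|_{s-2})$.
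\item If they have $C^{s}$ norm at most $\eta_{s}$, then $\|v\|_{s}\leq C_{s}\|Lv\|_{s}$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\|v\|_{s}\leq C_{s}(\|W\|+\|\p_{1}^{2}v\|_{s-2})$. This is immediate for derivatives containing $\p_{1}^{2}$. For the others, expand $v$ in a sine series in $x_{1}$ and a Fourier series in $x'$. By Lemma \ref{energy} and \eqref{poincare},
\[
\|W\|^{2}\leq C_{s}\big(\eta_{s}\|v\|_{s}^{2}+\|L_{s}v\|\,\|W\|\big),
\]
and (1) follows if $\eta_{s}$ is small. In case (2), both $\|L_{s}v-(\p')^{s}Lv\|$ and $\|\p_{1}^{2}v-Lv\|_{s-2}$ are at most $C_{s}\eta_{s}\|v\|_{s}$, and can be absorbed.
\end{proof}

\subsection{Nonlinear equations}

Let $Jw=(w,\p w,\p\p'w)$ be the second order jet of $w$ with $\p_{1}^{2}w$ omitted. We consider equations
\begin{equation}\label{solved}
\p_{1}^{2}w=\Phi(x,Jw)
\end{equation}
on $\Cyl$ or on a bounded smooth domain, with $\Phi=\Phi(x,U)$ smooth. The linearization at $w$ is $Lv=\p_{1}^{2}v-\Phi_{U}(x,Jw)\cdot Jv$.

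\begin{lemma}\label{chain}
Let $w$ be a smooth solution of \eqref{solved}, let $L$ be the linearization at $w$, and let $s>n+6$.
\begin{enumerate}
\item The norm $\|L_{s}w\|$ is bounded in terms of $\|w\|_{s-1}$ and bounds for the derivatives of $\Phi$ of order at most $s$ at the points $(x,Jw(x))$.
\item Suppose $\Phi-\Phi_{0}=O(\eps)$ in $C^{s}$, where $\Phi_{0}$ is a fixed smooth function of $\p\p'w$ alone. If $\|w\|_{s-1}\leq1$, then $\|L_{s}w\|\leq C(\eps+\|w\|_{s-1}^{2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu$ be a multiindex of length $s$ in $x'$, and $U(x)$ any smooth vector function. By the chain rule, $\p^{\nu}[\Phi(x,U)]$ is a sum of terms
\begin{equation}\label{terms}
(\p_{x}^{\gamma_{0}}\p_{U}^{r}\Phi)(x,U)\ \p^{\gamma_{1}}U\cdots\p^{\gamma_{r}}U,\qquad\gamma_{0}+\dots+\gamma_{r}=\nu,\quad\gamma_{1},\dots,\gamma_{r}\neq0.
\end{equation}
Since $2(s-2)>s$, this sum is affine in the derivatives of $U$ of order at least $s-2$. Its linearization in $U$ is $\dot U\mapsto\p^{\nu}(\Phi_{U}\cdot\dot U)$. So for $|\gamma|\leq2$ the coefficient of $\p^{\nu-\gamma}U$ is $\binom{\nu}{\gamma}\p^{\gamma}[\Phi_{U}(x,U)]$, exactly as in Leibniz' rule.

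Now take $U=Jw$ and apply $\p^{\nu}$ to \eqref{solved}. By the preceding paragraph, the terms containing a derivative of $w$ of order at least $s$ make up the corresponding component of $L_{s}w$. Thus that component equals a sum of terms \eqref{terms} involving only derivatives of $w$ of order at most $s-1$.

In each such term, all factors $\p^{\gamma_{i}}U$ but one are derivatives of $w$ of order at most $\frac s2+2<s-1-\frac n2$. They are bounded by $C\|w\|_{s-1}$ by Sobolev's inequality, and (1) follows. In a term coming from $\Phi_{0}$ we have $\gamma_{0}=0$ and all $|\gamma_{i}|\leq s-3$, so that $r\geq2$. This gives (2).
\end{proof}

\subsection{An inequality along orbits}

\begin{lemma}\label{orbit}
Let $Z$ be a compact subset of the interior of $\Cyl$, and let $e_{0}\geq0$ be continuous near $Z$. Let $X_{\sigma}$ be $C^{1}$ vector fields on $\Cyl$, with $X_{\sigma}x_{1}=1$, that converge in $C^{1}$ to $X_{0}$ as $\sigma\to0$. Suppose that no arc of an orbit of $X_{0}$ is contained in $Z\cap\{e_{0}>0\}$. Then for every $\eta>0$ there are a neighbourhood $N$ of $Z$ and $\sigma_{0}>0$ such that
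\[
\int e_{0}f^{2}\leq\eta\int|X_{\sigma}f|^{2},\qquad f\in C_{c}^{1}(N),\quad\sigma<\sigma_{0}.
\]
\end{lemma}

\begin{proof}
We may assume that $e_{0}$ is continuous on $\Cyl$. The orbits of $X_{\sigma}$ are parametrized by $x_{1}\in[-2,2]$, and the flows have Jacobians bounded above and below uniformly for small $\sigma$. So it suffices to prove the inequality on each orbit, with an arbitrary constant $\eta'>0$.

If this fails, there are $\sigma_{j}\to0$, orbits $\gamma_{j}$ of $X_{\sigma_{j}}$, and $f_{j}\in C_{c}^{1}(-2,2)$ such that
\[
\int(f_{j}')^{2}=1,\qquad\int e_{0}(\gamma_{j})f_{j}^{2}\geq\eta',\qquad f_{j}(t)=0\ \text{ if }\operatorname{dist}(\gamma_{j}(t),Z)\geq1/j.
\]
By the Arzel\`a--Ascoli theorem we may assume that $f_{j}\to f$ and $\gamma_{j}\to\gamma$ uniformly, where $\gamma$ is an orbit of $X_{0}$. Then $\int e_{0}(\gamma)f^{2}\geq\eta'$, so on some interval both $e_{0}(\gamma)>0$ and $f\neq0$. But $f(t)\neq0$ forces $\gamma(t)\in Z$. This contradicts the hypothesis.
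\end{proof}

\section{Smooth solutions via rotation of the null direction}

We assume the hypotheses of Theorem \ref{general}. A linear change of variables only alters $G$, so we may suppose that $g_{ij}(0)=\delta_{ij}$ and that $\mathcal{U}$ is a neighbourhood of the first coordinate vector $\mathbf{e}_{1}$. Let $D$ be a small closed ball about $0$ in $\R^{n-1}$. Choose rotations $R_{\theta}$, depending smoothly on $\theta\in D$, such that $R_{\theta}\mathbf{e}_{1}$ is a positive multiple of $(1,\theta)$.

For small $\eps>0$, write the unknown in \eqref{MA} at the point $\eps R_{\theta}x$ as $\eps^{3/2}u(x)$. We keep the letters $g$ and $k$ for the metric $\eps^{-2}(\eps R_{\theta})^{*}g$ and the function $k(\eps R_{\theta}x)$. The equation becomes
\begin{equation}\label{scaled}
\det\nabla^{2}u=\kappa_{0}(x,u,\p u)\equiv\eps^{n/2}k(x)\,G(\eps R_{\theta}x,\eps^{3/2}u,\eps^{1/2}R_{\theta}\p u).
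\end{equation}
On bounded sets, $\kappa_{0}$ and the Christoffel symbols are $O(\eps)$, and so are their derivatives in all variables, including $\theta$.

\subsection{A family of solutions of finite smoothness}

Let $B=B(0,1)$. Fix $\zeta\in C_{c}^{\infty}(B(0,\frac32))$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B$. Fix also a smooth $\chi\geq0$ on $\Cyl$ whose zero set is $\overline{B(0,\frac12)}$. Given $w$ on $\Cyl$, put $u=\frac12|x'|^{2}+w$ on $B(0,\frac32)$. For $0\leq\tau\leq1$ and $0\leq\sigma\leq\eps$ define
\[
M_{ij}=E_{ij}+\p_{ij}w-\tau\zeta\,\Gamma_{ij}^{l}\p_{l}u,\qquad\kappa=\tau\big(\zeta\kappa_{0}(x,u,\p u)+\eps\chi\big)+\sigma,
\]
where $E=\operatorname{diag}(0,1,\dots,1)$. We consider the problem
\begin{equation}\label{dirichlet}
\det M=\kappa\ \text{ on }\Cyl,\qquad w=0\ \text{ on }\p\Cyl.
\end{equation}
When $\tau=1$ we have $M=\nabla^{2}u$ on $B$. If also $\sigma=0$, the equation is \eqref{scaled} on $B(0,\frac12)$.

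Restrict $Jw$ to a small fixed ball about $0$. Then the block $M'=(M_{\alpha\beta})$ is close to the identity. Let $(M^{\alpha\beta})$ be its inverse, and set
\[
h^{\alpha}=M^{\alpha\beta}M_{\beta1},\qquad\mu=\kappa/\det M'.
\]
The equation $\det M=\kappa$ is equivalent to
\begin{equation}\label{schur}
M_{11}=M_{1\alpha}M^{\alpha\beta}M_{\beta1}+\mu,
\end{equation}
which has the form \eqref{solved}. Its linearization has principal part
\begin{equation}\label{A}
A^{ij}\xi_{i}\xi_{j}=(\xi_{1}-h^{\alpha}\xi_{\alpha})^{2}+\mu M^{\alpha\beta}\xi_{\alpha}\xi_{\beta},\qquad\text{so that}\quad X=\p_{1}-h^{\alpha}\p_{\alpha}.
\end{equation}
Since $\kappa\geq0$, the linearization is admissible at every such $w$, whether or not $w$ is a solution. It is elliptic where $\kappa>0$. Where $\tau\zeta=1$, and with $\kappa=\kappa(x,u,p)$, its other coefficients are
\begin{equation}\label{bc}
b^{l}=A^{ij}\Gamma_{ij}^{l}+\kappa_{p_{l}}/\det M',\qquad c=\kappa_{u}/\det M'.
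\end{equation}

Let $\Phi_{0}$ be the function $\Phi$ obtained for $\tau=\sigma=0$. It depends only on $\p\p'w$, and it vanishes at $0$ together with its gradient. In any fixed $C^{r}$ norm,
\begin{equation}\label{Phi}
\Phi-\Phi_{0}=O(\eps),\qquad\p_{\theta}\Phi=O(\eps),\qquad\p_{\sigma}\Phi=O(1).
\end{equation}
Fix $m=2n+12$, so that $H^{m}(\Cyl)$ embeds compactly in $C^{n+11}(\Cyl)$.

\begin{theorem}\label{family}
Let $\eps$ be sufficiently small and $\tau=1$. For all $\theta\in D$ and $0<\sigma\leq\eps$, problem \eqref{dirichlet} has a smooth solution $w_{\theta,\sigma}$, and
\[
\|w_{\theta,\sigma}\|_{m}\leq C\eps,\qquad\|w_{\theta,\sigma}-w_{\theta',\sigma'}\|_{C^{2}}\leq C\big(\eps|\theta-\theta'|+|\sigma-\sigma'|\big),
\]
with $C$ independent of all the parameters.
\end{theorem}

\begin{proof}
If $\|w\|_{m}$ is small, the linearization at $w$ differs from $\p_{1}^{2}$ by coefficients that are $O(\eps+\|w\|_{m})$ in $C^{n+3}$. Suppose that $w$ is also a smooth solution of \eqref{dirichlet}, for some $\tau$. By \eqref{Phi} and the usual composition estimate in $H^{m-2}$,
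\[
\|\p_{1}^{2}w\|_{m-2}=\|\Phi(x,Jw)\|_{m-2}\leq C(\eps+\|w\|_{m}^{2}).
\]
Lemma \ref{chain}(2) gives the same bound for $\|L_{m}w\|$, and Corollary \ref{coarse}(1) then gives it for $\|w\|_{m}$. So there are constants $\eta_{*}>0$ and $C_{*}$, independent of the parameters, such that for small $\eps$
\begin{equation}\label{bootstrap}
\|w\|_{m}\leq\eta_{*}\quad\Longrightarrow\quad\|w\|_{m}\leq C_{*}\eps\leq\eta_{*}/2.
\end{equation}

Fix $\theta$ and $\sigma>0$. Consider the set of $\tau\in[0,1]$ for which there is a smooth solution with $\|w\|_{m}\leq C_{*}\eps$. It contains $0$, with $w=\frac\sigma2(x_{1}^{2}-4)$. It is closed: a limit of such solutions is a $C^{3}$ solution of an elliptic Dirichlet problem, since $\kappa\geq\sigma$, and is therefore smooth by Schauder theory \cite{GiTr}.

The set is also open. The linearized Dirichlet problem is elliptic of index zero, and it is injective by Corollary \ref{coarse}(2). The implicit function theorem in $C^{m,1/2}$ gives solutions for nearby $\tau$. They are smooth, and they obey the required bound by \eqref{bootstrap}. Hence the set contains $\tau=1$.

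Let $v=w_{\theta,\sigma}-w_{\theta',\sigma'}$. Then
\[
\bar Lv=\Phi_{\theta,\sigma}(x,Jw_{\theta',\sigma'})-\Phi_{\theta',\sigma'}(x,Jw_{\theta',\sigma'}),
\]
where $\bar L$ is the average of the linearizations, with parameters $(\theta,\sigma)$, along the segment joining the two solutions. An average of admissible operators is admissible. By \eqref{Phi}, the right side is $O(\eps|\theta-\theta'|+|\sigma-\sigma'|)$ in $H^{n+3}$. Now apply Corollary \ref{coarse}(2) with $s=n+3$, and Sobolev's inequality.
\end{proof}

It follows that $w_{\theta,\sigma}$ converges as $\sigma\to0$ in $C^{2}$, and by compactness also in $C^{n+11}$. The limit $w_{\theta,0}$ solves \eqref{dirichlet} with $\sigma=0$ and satisfies both estimates of the theorem.

\subsection{A conditional smoothness theorem}

In this subsection $\theta$ is fixed. Let $u_{\sigma}=\frac12|x'|^{2}+w_{\theta,\sigma}$ on $B$, let $X_{\sigma}$ be the vector field \eqref{A} of $w_{\theta,\sigma}$ on $\Cyl$, and put
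\[
Z\equiv\{x:|x|\leq\tfrac12,\ k(x)=0\}.
\]
This is the set where $\kappa=0$ when $\sigma=0$.

We will use coordinates of the form $(x_{1},y(x))$ on $B$, close to the given ones. In such coordinates $u_{\sigma}$ satisfies $\det\nabla^{2}u=\kappa$, with $\kappa$ divided by the square of the Jacobian. So \eqref{schur}, \eqref{A} and \eqref{bc} remain valid, with the new $M$, $\Gamma$ and $\kappa$. The vector field $X_{\sigma}$ does not change. Indeed, it is characterized by the conditions that $Xx_{1}=1$ and that $\nabla^{2}u(X,\cdot)$ is a multiple of $dx_{1}$.

Define the \emph{adapted coordinates} by $X_{0}y=0$, with $y=x'$ on $\{x_{1}=0\}$. Since $X_{0}-\p_{1}=O(\eps)$ in $C^{5}$, they are of class $C^{5}$ and differ from the given coordinates by $O(\eps)$ in $C^{5}$. Let $e_{0}$ be the function $e$ of \eqref{Xe} for the linearization at $u_{0}$, computed in adapted coordinates. It is a bounded continuous function on $B$.

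\begin{lemma}\label{codazzi}
The function $e_{0}$ vanishes on $Z\setminus\Sigma_{k}$. Every arc of an orbit of $X_{0}$ that is contained in $Z$ is a geodesic arc, up to parametrization.
\end{lemma}

\begin{proof}
In adapted coordinates $h=0$. Hence
\[
M_{1\alpha}=0,\qquad M_{11}=\mu,\qquad A^{1\alpha}=0,\qquad A^{\alpha\beta}=\mu M^{\alpha\beta}.
\]
The covariant derivatives of the tensor $M=\nabla^{2}u_{0}$ therefore satisfy
\[
\nabla_{1}M_{1\beta}=-\Gamma_{11}^{\alpha}M_{\alpha\beta}-\Gamma_{1\beta}^{1}\mu,\qquad\nabla_{\beta}M_{11}=\p_{\beta}\mu-2\Gamma_{1\beta}^{1}\mu.
\]
By the Ricci identity, which is the Codazzi identity for a Hessian, $\rho_{\beta}\equiv\nabla_{1}M_{1\beta}-\nabla_{\beta}M_{11}$ is a contraction of $\mathrm{Rm}$ with $\p u_{0}$. Thus
\begin{equation}\label{gamma}
\Gamma_{11}^{\alpha}M_{\alpha\beta}=-\p_{\beta}\mu+\Gamma_{1\beta}^{1}\mu-\rho_{\beta},\qquad|\rho_{\beta}|\leq Ck.
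\end{equation}

The nonnegative functions $k$ and $\mu$ vanish on $Z$, and so do their gradients. It follows that $\rho_{\beta}$ and $\p\rho_{\beta}$ vanish on $Z$. By \eqref{gamma}, $\Gamma_{11}^{\alpha}=0$ on $Z$. So $\nabla_{\p_{1}}\p_{1}$ is a multiple of $\p_{1}$ there, which proves the second assertion.

At a point of $Z\setminus\Sigma_{k}$ the $2$-jets of $k$ and $\chi$ vanish. Evaluated along $u_{0}$, the functions $\mu$, $\kappa_{p_{l}}$ and $\kappa_{u}$ are combinations of $k$ and $\chi$ with $C^{2}$ coefficients, so their $2$-jets vanish as well. This gives $\p^{2}A=0$ and $c=0$ at the point. Differentiating \eqref{gamma} gives $\p\Gamma_{11}^{\alpha}=0$ there, and then $\p b'=0$ by \eqref{bc}.
\end{proof}

\begin{theorem}\label{provisional}
Let $\eps$ be sufficiently small, independently of $\theta$. If no arc of an orbit of $X_{0}$ is contained in $Z\cap\Sigma_{k}$, then $u_{0}\in C^{\infty}(B)$.
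\end{theorem}

\begin{proof}
On a compact subset of $B\setminus Z$ the equation is elliptic uniformly in $\sigma$, and $u_{\sigma}$ is bounded in $C^{3}$. The interior Schauder estimates for the differentiated equation show that
\begin{equation}\label{offZ}
\text{each derivative of }u_{\sigma}\text{ is locally bounded in }B\setminus Z\text{, uniformly in }\sigma.
\end{equation}
Let $B'=B(0,\frac34)$. We prove by induction on $s\geq m$ that $u_{\sigma}$ remains bounded in $H^{s}(B')$ as $\sigma\to0$. Together with \eqref{offZ}, this implies the theorem. The case $s=m$ is in Theorem \ref{family}, so let $s>m$ and assume the bound in $H^{s-1}(B')$.

We use three kinds of constants. A constant $C$ is independent of $\eps$, $\theta$, $s$ and all the choices below. A constant $C_{s}$ may depend in addition on $s$. A constant $C'$ may depend on everything except $\sigma$. Let $0<\eta<1$; it will be chosen in terms of $s$.

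\medskip
\textbf{Step 1}: \emph{The cutoff and the coordinates.} By Lemma \ref{codazzi}, $Z\cap\{e_{0}>0\}\subset Z\cap\Sigma_{k}$. So Lemma \ref{orbit} applies and gives $N\subset B'$ and $\sigma_{0}$. Choose $\varphi\in C_{c}^{\infty}(N)$ equal to $1$ near $Z$.

Next approximate the adapted coordinates $(x_{1},y)$ in $C^{5}$ by \emph{smooth} coordinates $(x_{1},\tilde y)$. The quantities $e$, $h$ and $\p b^{1}$ are continuous functions of $x$, $\sigma$, and the $4$-jets of the solution and of the coordinate map. Also $u_{\sigma}\to u_{0}$ in $C^{4}$. So we can fix $\tilde y$ and decrease $\sigma_{0}$ so that, for $\sigma<\sigma_{0}$, the linearization $L$ at $u_{\sigma}$ in the coordinates $(x_{1},\tilde y)$ satisfies
\begin{equation}\label{small}
e\leq e_{0}+\eta,\qquad|h|\leq\eta,\qquad|\p b^{1}|\leq C\eps\qquad\text{on }B'.
\end{equation}
For the last inequality, note that $\Gamma$ and $\kappa_{p}$ are $O(\eps)$ in $C^{1}$ in these coordinates. We also have $e_{0}\leq C$.

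We now work in the coordinates $(x_{1},\tilde y)$. They are smooth and independent of $\sigma$, so \eqref{offZ} and the induction hypothesis hold in them. Their Jacobian lies between $\frac12$ and $2$, so \eqref{poincare} and the inequality of Lemma \ref{orbit} hold up to a fixed factor.

\medskip
\textbf{Step 2}: \emph{Derivatives containing $\p_{1}$ at most once.} Let $X=X_{\sigma}$, $V=(\p')^{s-1}u_{\sigma}$ and $W=(\p')^{s}u_{\sigma}$. By Lemma \ref{chain}(1) and the induction hypothesis, $L_{s-1}u_{\sigma}$ and $L_{s}u_{\sigma}$ have $L^{2}(B')$ norms at most $C'$. By \eqref{offZ}, all integrals over $\operatorname{supp}\p\varphi$ are at most $C'$.

Apply Lemma \ref{energy} with $s-1$ in place of $s$. Every term on the right is bounded, so $\|\varphi XV\|\leq C'$. Since $\p_{1}V=XV+h^{\alpha}\p_{\alpha}V$,
\begin{equation}\label{mixed}
\|\varphi\,\p_{1}V\|\leq\eta\|\varphi W\|+C'.
\end{equation}
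Put $S=\|X(\varphi W)\|$. By \eqref{poincare} and Lemma \ref{orbit},
\begin{equation}\label{two}
\|\varphi W\|\leq CS,\qquad\int e_{0}|\varphi W|^{2}\leq C\eta S^{2}.
\end{equation}
Now apply Lemma \ref{energy} at level $s$, writing $|\p V|^{2}=|W|^{2}+|\p_{1}V|^{2}$. Using \eqref{small}, and then \eqref{mixed} and \eqref{two}, we obtain
\begin{align*}
S^{2}&\leq2\|\varphi XW\|^{2}+C'\\
&\leq(C\eps+C_{s}\eta)\|\varphi W\|^{2}+C_{s}\int e_{0}|\varphi W|^{2}\\
&\qquad+C_{s}\|\varphi\,\p_{1}V\|\big(\|\varphi\,\p_{1}V\|+\|\varphi W\|\big)+C'\big(\|\varphi W\|+1\big)\\
&\leq(C\eps+C_{s}\eta)S^{2}+C'(S+1).
\end{align*}
We require $C\eps\leq\frac14$, a condition that does not involve $s$, and we choose $\eta$ so that $C_{s}\eta\leq\frac14$. Then $S\leq C'$. Hence $\varphi W$ and $\varphi\,\p_{1}V$ are bounded in $L^{2}$.

\medskip
\textbf{Step 3}: \emph{The remaining derivatives.} For $2\leq j\leq s$, apply $\p_{1}^{j-2}(\p')^{s-j}$ to the equation $\p_{1}^{2}u_{\sigma}=\Phi(x,Ju_{\sigma})$. This expresses $\p_{1}^{j}(\p')^{s-j}u_{\sigma}$ as a combination, with bounded coefficients, of derivatives of order $s$ containing $\p_{1}$ fewer than $j$ times. The remainder is a sum of terms of the type \eqref{terms} involving derivatives of order at most $s-1$, and is bounded in $L^{2}$ as in Lemma \ref{chain}. By induction on $j$, $\varphi\,\p^{s}u_{\sigma}$ is bounded in $L^{2}$. With \eqref{offZ}, this completes the induction on $s$.
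\end{proof}

\subsection{The choice of direction}

\begin{proof}[Proof of Theorem \ref{general}]
Call $\theta\in D$ \emph{exceptional} if the hypothesis of Theorem \ref{provisional} fails for it. We show that the exceptional set has Lebesgue measure zero.

Use the dilated but unrotated coordinates $z=R_{\theta}x$. In them the metric and the sets $\Sigma_{k}$ and $T_{k}$ do not depend on $\theta$. Let $h_{\theta}$ be the vector $h$ in \eqref{A} for $w_{\theta,0}$, in the coordinates $x$. By Theorem \ref{family},
\[
\|h_{\theta}\|_{C^{1}}\leq C\eps,\qquad\|h_{\theta}-h_{\theta'}\|_{C^{0}}\leq C\eps|\theta-\theta'|.
\]
At a point $|z|\leq\frac12$, the field $X_{0}$ of this solution is $R_{\theta}(1,-h_{\theta}(R_{\theta}^{-1}z))$. It is a positive multiple of a vector $(1,\omega(\theta,z))$. Here $\omega=F(\theta,h_{\theta}(R_{\theta}^{-1}z))$, with $F$ smooth and $F(\theta,0)=\theta$. Thus $\omega(\theta,z)-\theta$ is $O(\eps)$ and has Lipschitz constant $O(\eps)$ in $(\theta,z)$. For small $\eps$ we conclude that
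\begin{equation}\label{lip}
|\theta-\theta'|\leq2|\omega(\theta,z)-\omega(\theta',z')|+|z-z'|.
\end{equation}
If $D$ and $\eps$ are small, all these directions correspond to vectors in $\mathcal{U}$. We now fix $\eps$.

Let $T^{q}$ be the part of $T_{k}\cap\mathcal{U}$ lying over the hyperplane $\{z_{1}=q\}$. By \eqref{null} and Eilenberg's inequality \cite[2.10.25]{Fed}, $\mathcal{H}^{n-1}(T^{q})=0$ for almost every $q$. Choose a countable dense set $\mathcal{Q}$ of such $q$.

If $\theta$ is exceptional, an open arc of an orbit of $X_{0}$ lies in $Z\cap\Sigma_{k}$. It is a geodesic arc by Lemma \ref{codazzi}, and $z_{1}$ is strictly increasing along it. So for some $q\in\mathcal{Q}$ there is a point $z$ of the arc such that the unit vector at $z$ in the direction $(1,\omega(\theta,z))$ belongs to $T^{q}$. By \eqref{lip}, this vector determines $\theta$, in a Lipschitz manner. The exceptional set is therefore covered by countably many Lipschitz images of $\mathcal{H}^{n-1}$-null sets, and has measure zero in $\R^{n-1}$.

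Choose $\theta$ that is not exceptional. By Theorem \ref{provisional}, $u_{0}$ is a smooth solution of \eqref{scaled} on $B(0,\frac12)$. Its Hessian is nonnegative and has rank at least $n-1$, because $M'>0$ and the Schur complement $\mu$ is nonnegative. Undoing the scaling gives the required solution of \eqref{MA}.

Finally let $n=2$. At a point of $\Sigma_{k}$ the Hessian of $k$ is nonnegative and nonzero, so $\p_{i}^{2}k>0$ for some $i$. Near that point, $\Sigma_{k}$ is contained in the smooth curve $\{\p_{i}k=0\}$, and $T_{k}$ consists of unit tangent vectors of this curve. Thus $T_{k}$ is covered by countably many smooth curves in the unit tangent bundle, and $\mathcal{H}^{2}(T_{k})=0$.
\end{proof}

Theorem \ref{plane} and Corollary \ref{cor} follow by taking $g$ Euclidean. For the prescribed curvature statement, take $G=(1+|\p u|^{2})^{2}$.

\subsection{The isometric embedding}

\begin{proof}[Proof of Theorem \ref{embed}]
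We use the classical reduction to the Darboux equation; see \cite{HaHo} or \cite{Lin}. It states that if $|du|_{g}<1$, then the metric $g-du^{2}$ is flat exactly when
\[
\det\nabla^{2}u=K\det(g_{ij})\,\big(1-|du|_{g}^{2}\big).
\]
This is \eqref{MA} with $k=K$ and $G=\det(g_{ij})(1-g^{ij}p_{i}p_{j})$, restricted to the region where $G>0$. In two dimensions $|\mathrm{Rm}|\leq CK$, so Theorem \ref{general} provides a smooth solution $u$ near $0$ with $|du|_{g}<1$.

The smooth flat metric $g-du^{2}$ equals $dv_{1}^{2}+dv_{2}^{2}$ near $0$, for some smooth coordinates $v_{1},v_{2}$. Then $(v_{1},v_{2},u)$ is a smooth isometric embedding of a neighbourhood of $0$ in $\R^{3}$.
\end{proof}

\section{A counterexample for linear equations}

We now show that a segment of quadratic zeros in the controlled direction can obstruct smooth solvability. Let $\ell,\delta>0$, $I=[-\ell,\ell]$ and $J=(-2\ell,2\ell)$. Let $a_{0}$ be a smooth real function whose zero set is $I$, and put
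\begin{equation}\label{model}
P=\p_{x}^{2}+\p_{y}\,a\,\p_{y},\qquad a=\delta^{2}\big(y^{2}+a_{0}(x)^{2}\big).
\end{equation}

\subsection{Singular solutions of high order}

\begin{lemma}\label{singular}
There is a compact set $K_{0}\subset J\times J$ such that, for arbitrarily large $s$, there is a distribution $\phi_{s}\notin H^{-s}(\R^{2})$ supported in $K_{0}$ with $P\phi_{s}\in C^{\infty}$.
\end{lemma}

\begin{proof}
Take the Fourier transform in $y$, with dual variable $\lambda=e^{t}>0$, and write $\hat\phi=e^{-t/2}v(x,t)$. On $v$, the operator $-P$ acts as
\[
-\p_{x}^{2}+\delta^{2}\big(-\p_{t}^{2}+\tfrac14+a_{0}^{2}e^{2t}\big).
\]
Let $H_{T}$ be this operator with $e^{2t}$ replaced by $e^{2\max(t,T)}$, with Dirichlet conditions on $J\times\R$. Let $H_{\infty}$ be the Dirichlet realization on $I\times\R$, where $a_{0}=0$. On the $j$-th Dirichlet eigenfunction $\psi_{j}$ of $I$, the operator $H_{\infty}$ acts as $\delta^{2}(s_{j}^{2}-\p_{t}^{2})$, where
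\[
s_{j}=\Big(\frac14+\frac{\pi^{2}j^{2}}{4\ell^{2}\delta^{2}}\Big)^{1/2}\to\infty.
\]
Fix a large $j$, and choose $0<s<s_{j}<s'\leq s+1$ with $s,s'\notin\{s_{1},s_{2},\dots\}$. Put $E_{r}=e^{rt}L^{2}(J\times\R)$, $\Lambda=1+4\delta^{2}s'^{2}$ and $G_{T}=(H_{T}+\Lambda)^{-1}$. The operator $G_{\infty}$ is extended by zero outside $I\times\R$.

Conjugation by $e^{rt}$ changes the real part of the quadratic form of $H_{T}$ by $-\delta^{2}r^{2}\|v\|^{2}$. So for $0\leq r\leq2s'$ the operator $G_{T}$ extends boundedly to $E_{r}$, uniformly in $T\leq\infty$. The same is true of $\p_{t}G_{T}$ and $a_{0}e^{t}G_{T}$.

\medskip
\textbf{Step 1}: \emph{$G_{T}\to G_{\infty}$ in norm on $E_{s}$ and on $E_{s'}$.} Comparison of forms gives $G_{\infty}\leq G_{T}\leq G_{T}^{0}$ on $L^{2}$, where $G_{T}^{0}$ is defined using $e^{2T}$ in place of $e^{2\max(t,T)}$. Now $G_{T}^{0}$ is the Fourier multiplier in $t$ with symbol $S_{T}(1+\delta^{2}\omega^{2}S_{T})^{-1}$, $\omega\in\R$, where
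\[
S_{T}=\big(-\p_{x}^{2}+\delta^{2}a_{0}^{2}e^{2T}+\tfrac14\delta^{2}+\Lambda\big)^{-1}\quad\text{on }L^{2}(J).
\]
By monotone convergence of forms, the compact operators $S_{T}$ decrease strongly, and hence in norm, to the corresponding resolvent $S_{\infty}$ on $I$. The symbols of $G_{T}^{0}$ and $G_{\infty}$ differ in norm by at most $\|S_{T}-S_{\infty}\|$, for every $\omega$. So $G_{T}\to G_{\infty}$ in norm on $E_{0}$. Interpolating with the uniform bound on $E_{2s'}$ proves the assertion.

\medskip
\textbf{Step 2}: \emph{A growing solution.} Let $r\in\{s,s'\}$. On the $l$-th mode of $I$, the operator $1-\Lambda G_{\infty}$ acts in $E_{r}$ by the multiplier $z/(z+\Lambda)$, where $z=\delta^{2}(s_{l}^{2}+(\omega-ir)^{2})$. This is bounded away from zero, uniformly in $l$ and $\omega$. Outside $I\times\R$ the operator is the identity. So $1-\Lambda G_{\infty}$ is invertible on $E_{r}$, and by Step 1 so is $1-\Lambda G_{T}$ for large $T$.

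Take $f=\psi_{j}(x)f_{0}(t)$, with $f_{0}\in C_{c}^{\infty}$ nonnegative and not identically zero. Set
\[
v_{T,r}=(1-\Lambda G_{T})^{-1}G_{T}f\in E_{r},
\]
so that $H_{T}v_{T,r}=f$. We claim that $v_{\infty,s}\neq v_{\infty,s'}$. Otherwise $\delta^{2}(s_{j}^{2}-\p_{t}^{2})v_{0}=f_{0}$ would have a solution in $e^{st}L^{2}\cap e^{s't}L^{2}$. Such a solution vanishes near $-\infty$ and is a multiple of $e^{-s_{j}t}$ near $+\infty$. Integrating against $e^{-s_{j}t}$ would give $\int f_{0}e^{-s_{j}t}dt=0$, which is false.

By Step 1 we can therefore fix a finite $T$ with $v\equiv v_{T,s'}-v_{T,s}\neq0$. Then $H_{T}v=0$, and $v\notin E_{s}$ since $1-\Lambda G_{T}$ is injective on $E_{s}$. On every half strip $\{t<t_{0}\}$ both terms of $v$ lie in $E_{s}$. Hence on every half strip $\{t>t_{0}\}$,
\begin{equation}\label{growth}
v\notin E_{s},\qquad\text{while}\qquad v,\ \p_{t}v,\ a_{0}e^{t}v\in E_{s'}.
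\end{equation}

\medskip
\textbf{Step 3}: \emph{Localization.} Let $\varrho(t)$ be smooth, equal to $0$ for $t<T+1$ and to $1$ for $t>T+2$. Define $\phi$ on $J\times\R$ by $\hat\phi=e^{-t/2}\varrho v$ for $\lambda>0$, and $\hat\phi=0$ for $\lambda\leq0$. The transform of $P\phi$ is smooth and compactly supported in $\lambda$, so $P\phi$ is smooth. By ellipticity, $\phi$ is smooth off $I\times\{0\}$.

Multiplication by $y$ corresponds to $ie^{-t}\p_{t}$, and $s'-1\leq s$. So \eqref{growth} shows that $y\phi$ and $a_{0}\phi$ belong to $L^{2}(J;H^{-s}(\R))$, while $\phi$ does not. Fix $\chi_{1}\in C_{c}^{\infty}(J)$ equal to $1$ near $I$, independently of $s$, and put $\phi_{s}=\chi_{1}(x)\chi_{1}(y)\phi$. Then $\phi-\phi_{s}\in L^{2}(J;H^{-s})$, and hence $\phi_{s}\notin L^{2}(J;H^{-s})$.

The function $P\phi_{s}$ is smooth, so the wave front set of $\phi_{s}$ contains only multiples of $dy$. The full Fourier transform of $\phi_{s}$ thus decays rapidly in the cone $|\lambda|\leq|\xi|$, where $\xi$ is dual to $x$. Outside that cone $|\lambda|\approx|(\xi,\lambda)|$. Therefore $\phi_{s}\notin H^{-s}(\R^{2})$.
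\end{proof}

\subsection{Proof of Theorem \ref{linear}}

Let $Q=\overline{J\times J}$, and multiply each $\phi_{s}$ by a nonzero constant so that $\|P\phi_{s}\|_{L^{1}}\leq1$. If $Pu=f$ with $u$ smooth near $Q$, then for all $s$
\[
|\langle\phi_{s},f\rangle|=|\langle P\phi_{s},u\rangle|\leq\sup_{Q}|u|.
\]
Suppose that such a $u$ existed for every smooth $f$ supported in $Q$. By the Banach--Steinhaus theorem, the distributions $\phi_{s}$ would have uniformly bounded order, contrary to Lemma \ref{singular}. So for every $\ell$, $\delta$ and $a_{0}$ there is a smooth $f$ supported in $Q$ for which $Pu=f$ has no smooth solution near $Q$. Since $P$ is real, we may take $f$ real.

Now choose closed squares $Q_{i}$, with centres $(x_{i},0)$, that shrink to the origin. Choose cutoffs $\zeta_{i}$ equal to $1$ near $Q_{i}$, whose supports are pairwise disjoint and also shrink to the origin. Let $a_{i}(x)$ be smooth and vanish exactly on the middle half of the projection of $Q_{i}$ to the $x$-axis. If $\delta_{i}>0$ tends to zero fast enough, both sums in
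\[
a=\Big(\sum_{i}\delta_{i}\zeta_{i}\,y\Big)^{2}+\Big(\sum_{i}\delta_{i}\zeta_{i}\,a_{i}(x)\Big)^{2}
\]
are smooth.

Near $Q_{i}$ the operator $P=\p_{x}^{2}+\p_{y}a\p_{y}$ is a translate of \eqref{model}. So there is a smooth $f_{i}$ supported in $Q_{i}$ for which $Pu=f_{i}$ has no smooth solution near $Q_{i}$. Take $f=\sum_{i}c_{i}f_{i}$, with $c_{i}>0$ so small that $f$ is smooth. Every neighbourhood of the origin contains a neighbourhood of some $Q_{i}$ on which $f=c_{i}f_{i}$. Hence $Pu=f$ has no smooth solution in any neighbourhood of the origin. \qed

\end{document}
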